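\documentclass[11pt,reqno]{amsart}
\usepackage[T1]{fontenc}
\usepackage{lmodern,amsmath,amssymb,amsthm,mathtools,enumitem}
\usepackage[margin=1in]{geometry}
\usepackage[hidelinks]{hyperref}

\numberwithin{equation}{section}
\newtheorem{theo}[equation]{Theorem}
\newtheorem{lemma}[equation]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[equation]{Definition}

\newcommand{\Gm}{\Gamma}
\newcommand{\N}{\mathbb{N}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\0}{\varnothing}
\newcommand{\set}[1]{\{#1\}}
\newcommand{\defeq}{\coloneqq}
\newcommand{\emphd}[1]{\textbf{\textsf{#1}}}
\DeclareMathOperator{\Vis}{Vis}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\supp}{supp}
\renewcommand{\epsilon}{\varepsilon}
\renewcommand{\phi}{\varphi}
\renewcommand{\leq}{\leqslant}
\renewcommand{\geq}{\geqslant}
\newenvironment{scproof}[1][Proof]{\begin{proof}[\textsc{#1}]}{\end{proof}}

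\title{Ornstein Theory for Baire Category via the Local Lemma}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{Primary 37B05, 37B10; Secondary 37A35, 54E52, 05D40}
\keywords{Bernoulli flow, disjointness, generic dynamics, specification, Lov\'asz Local Lemma}

\begin{document}

\begin{abstract}
Glasner, Tsankov, Weiss, and Zucker proved that the Bernoulli shift $2^\Gm$ of an infinite group $\Gm$ is disjoint from all minimal flows. In ergodic theory, the disjointness theorem for Bernoulli shifts is accompanied by the structure theory of Sinai and Ornstein. We develop such a theory for Baire category, over every countably infinite group. Our main result is an isomorphism theorem: each faithful expansive flow with specification, and in particular each faithful strongly irreducible subshift, becomes conjugate to $2^\Gm$ once meager sets are discarded. We also determine exactly which flows are generically disjoint from $2^\Gm$, prove an analog of Sinai's factor theorem, and characterize the generic factors of $2^\Gm$. Finally, we show that the analog of Ornstein's factor theorem fails for every $\Gm$, including $\Z$.
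\end{abstract}

\maketitle

\section{Introduction}

In this paper $\Gm$ is a countably infinite group with identity $\one$. We fix a right-invariant metric $d$ on $\Gm$ with finite balls and write $|\gamma| \defeq d(\gamma,\one)$ and $B_r \defeq \set{\gamma : |\gamma| \leq r}$. Thus $B_rE$ is the $r$-neighborhood of a set $E \subseteq \Gm$. By a \emphd{$\Gm$-space} we mean a nonempty Polish space on which $\Gm$ acts by homeomorphisms, and a \emphd{$\Gm$-flow} is a compact $\Gm$-space. For a point $x$ and a set $U$, let $\Vis(x,U) \defeq \set{\gamma \in \Gm : \gamma x \in U}$. A $\Gm$-space is \emphd{transitive} if its nonempty invariant open sets are dense, and \emphd{essentially free} if the fixed set of each $\gamma \neq \one$ is nowhere dense. The basic examples are the \emphd{Bernoulli shifts} $K^\Gm$, where $K$ is a Polish space with at least two points and $(\gamma x)(\delta) \defeq x(\delta\gamma)$. As usual, $n = \set{0,\ldots,n-1}$ for $n \in \N$.

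A \emphd{joining} of flows $X$ and $Y$ is a closed invariant subset of $X \times Y$ with full projections, and $X$, $Y$ are \emphd{disjoint} if no proper subset of $X \times Y$ is a joining. These definitions are due to Furstenberg \cite{Fur}, as is the case $\Gm = \Z$ of the following theorem.

\begin{theo}[Glasner--Tsankov--Weiss--Zucker \cite{GTWZ}]\label{theo:GTWZ}
The shift $2^\Gm$ is disjoint from every minimal $\Gm$-flow.
\end{theo}

Bernshteyn \cite{Ber20} found a short proof based on the Lov\'asz Local Lemma (the LLL); see \cite{BF} for later developments. It is also shown in \cite{GTWZ} that $2^\Gm$ can be replaced by any strongly irreducible subshift.

Theorem~\ref{theo:GTWZ} is modeled on ergodic theory, where much more is known. By the theorems of Furstenberg \cite{Fur} and Sinai \cite{Sin}, an ergodic transformation either is disjoint from all Bernoulli shifts or has a nontrivial Bernoulli factor. By Ornstein's theory \cite{Orn}, sufficiently independent processes are isomorphic to Bernoulli shifts, and so are all factors of Bernoulli shifts. This suggests three topological questions. Do strongly irreducible subshifts behave like $2^\Gm$ because they \emph{are} $2^\Gm$ in some sense? What is the exact obstruction to disjointness from $2^\Gm$? Is every factor of $2^\Gm$ Bernoulli?

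We answer all three in the setting of \emph{generic dynamics} \cite{SWW,Wei}, in which meager sets play the part of null sets. Two $\Gm$-spaces are \emphd{generically isomorphic} if they have invariant dense $G_\delta$ subsets that are equivariantly homeomorphic. A \emphd{generic factor map} from $X$ to $Y$ is a continuous equivariant map $\pi \colon X_0 \to Y$, defined on an invariant dense $G_\delta$ set $X_0 \subseteq X$, such that $\pi(X_0)$ is dense and the image of each nonempty open subset of $X_0$ is somewhere dense. A joining is \emphd{generic} if both its projections are generic factor maps, and two flows are \emphd{generically disjoint} if their product is their only generic joining. The starting point is the following result.

\begin{theo}[Keane--Weiss {\cite[Theorem~2]{Wei}}]\label{theo:KW}
All Bernoulli shifts over $\Gm$ are generically isomorphic.
\end{theo}

Let $X$ be a flow with a compatible metric $\varrho$. Say that $x$ \emphd{$\epsilon$-shadows} $y$ on $E \subseteq \Gm$ if $\varrho(gx,gy) \leq \epsilon$ for all $g \in E$. The flow is \emphd{expansive} if, for some $c > 0$, no point $c$-shadows a different point on all of $\Gm$. It has \emphd{specification} if for each $\epsilon > 0$ there is $R$ with the following property: given points $x_1$, \ldots, $x_k$ and finite sets $E_1$, \ldots, $E_k$ at pairwise distances greater than $R$, some point $\epsilon$-shadows $x_i$ on $E_i$ for every $i$. (This is also called weak specification \cite{LS}; no periodicity is required.) The subshifts of $k^\Gm$ with specification are exactly the strongly irreducible ones. Our main result is the following.

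\begin{theo}\label{theo:iso}
Every faithful expansive $\Gm$-flow with specification is generically isomorphic to $2^\Gm$.
\end{theo}

Taking the closure of the graph of an isomorphism, we see that any two such flows have a common almost one-to-one extension, whatever their entropies and dimensions. Besides faithful strongly irreducible subshifts, the theorem covers mixing Anosov diffeomorphisms and nontrivial expansive algebraic $\Z^d$-actions with completely positive entropy \cite{LS}. Unlike a full shift, such a flow has no blank symbol out of which to build markers. It need not even have a periodic point, as Hochman \cite{Hoc} showed for $\Gm = \Z^2$. We use the LLL to produce a substitute.

For the second question, call a flow $X$ \emphd{transient} if there is a nonempty open set $V \subseteq X$ such that $\Vis(x,V)$ is finite for a dense set of points $x$.

\begin{theo}\label{theo:disj}
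The following statements are equivalent for every $\Gm$-flow $X$:
\begin{enumerate}[label=\normalfont(\roman*)]
\item\label{it:join} $X$ is not generically disjoint from $2^\Gm$;
\item\label{it:trans} $X$ is transient.
\end{enumerate}
If $X$ is transitive, essentially free, and without isolated points, then they are also equivalent to:
\begin{enumerate}[label=\normalfont(\roman*),resume]
\item\label{it:sinai} $2^\Gm$ is a generic factor of $X$.
\end{enumerate}
\end{theo}

Minimal flows are not transient, and Theorem~\ref{theo:GTWZ} is recovered from the proof (see \S\ref{sec:disj}).

For the third question, say that a $\Gm$-space $X$ has the \emphd{join property} if each nonempty open set $U$ can be assigned a number $r(U) \geq 0$ so that $\bigcap_{i=1}^k \gamma_i^{-1}U_i \neq \0$ whenever $d(\gamma_i,\gamma_j) > r(U_i) + r(U_j)$ for all $i \neq j$. For subshifts of $\N^\Gm$, this notion was introduced by Bernshteyn \cite{Ber21}, who proved that a subshift receives a Baire measurable equivariant map from a comeager part of the full shift if and only if it contains a subshift with the join property. We need the following refinement of his result.

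\begin{theo}\label{theo:factor}
A $\Gm$-space is a generic factor of $2^\Gm$ if and only if it has the join property.
\end{theo}

In view of Theorem~\ref{theo:iso}, one might expect every essentially free space with the join property to be generically Bernoulli. In the measurable setting, factors of Bernoulli shifts are Bernoulli for all amenable groups \cite{OW}, though not for all groups \cite{Pop}. For Baire category, the answer is always negative.

\begin{theo}\label{theo:example}
There is an essentially free $\Gm$-flow $X$ such that each of $X$ and $2^\Gm$ is a generic factor of the other, but $X$ is not generically isomorphic to $2^\Gm$.
\end{theo}

Theorem~\ref{theo:iso} comes from an abstract criterion, which plays the role of the very weak Bernoulli condition. It strengthens the join property by asking that the pieces can be joined without creating unwanted visits to one fixed open set.

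\begin{defn}\label{defn:super}
A $\Gm$-space $X$ has the \emphd{superposition property} if there exist an open set $V$, a dense invariant set $A$, finite sets $P(a) \supseteq \Vis(a,V)$ for $a \in A$, and numbers $r(a,U) \geq 0$ for $a \in A$ and open $U \ni a$, such that:
\begin{enumerate}[label=(S\arabic*)]
\item\label{S1} some point of $A \cap V$ has trivial stabilizer;
\item\label{S2} for every finite, possibly empty, family of triples $(a_i,U_i,\gamma_i)$, where $U_i$ is an open neighborhood of $a_i \in A$ and $d(\gamma_i,\gamma_j) > r(a_i,U_i) + r(a_j,U_j)$ for $i \neq j$, there is $b \in A$ with
\[
\gamma_i b \in U_i \ \text{ for all } i \qquad\text{and}\qquad \Vis(b,V) \subseteq \bigcup\nolimits_i P(a_i)\gamma_i.
\]
\end{enumerate}
We call $b$ a \emphd{superposition} of the given triples.
\end{defn}

\begin{theo}\label{theo:super}
Any two $\Gm$-spaces with the superposition property are generically isomorphic.
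\end{theo}

Each Bernoulli shift $K^\Gm$ has this property: fix $o \in K$, let $V \defeq \set{x : x(\one) \neq o}$, and let $A$ consist of the points equal to $o$ outside a finite set. So Theorem~\ref{theo:super} contains Theorem~\ref{theo:KW}. Its proof is a back-and-forth construction of a hierarchy of markers. The use of such hierarchies to build isomorphisms goes back to Keane and Smorodinsky \cite{KS}.

After recalling the LLL in \S\ref{sec:LLL}, we reduce Theorem~\ref{theo:iso} to Theorem~\ref{theo:super} in \S\ref{sec:spec} and prove the latter in \S\ref{sec:super}. Theorems~\ref{theo:disj}, \ref{theo:factor}, and \ref{theo:example} are proved in \S\S\ref{sec:disj}--\ref{sec:example}.

\section{The Lov\'asz Local Lemma}\label{sec:LLL}

Consider a family of independent random variables, each uniformly distributed on a finite set. Let $\mathcal{B}$ be a family of events, each determined by a specified finite set of these variables. Two distinct events are \emphd{neighbors} if their sets of variables intersect. A \emphd{solution} is an assignment of values to all the variables under which no event in $\mathcal{B}$ occurs.

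\begin{theo}[Erd\H{o}s--Lov\'asz \cite{EL}; see {\cite[\S5.1]{AS}}]\label{theo:LLL}
A solution exists in each of the following cases:
\begin{enumerate}[label=\normalfont(\alph*)]
\item\label{LLL:sym} every event has probability at most $p$ and at most $\Delta$ neighbors, and $ep(\Delta+1) < 1$;
\item\label{LLL:gen} $\mathcal{B}$ is finite and there are weights $w(E) \in [0,1)$ such that $\mathbb{P}[E] \leq w(E)\prod_{E'}(1-w(E'))$ for all $E \in \mathcal{B}$, where $E'$ ranges over the neighbors of $E$.
\end{enumerate}
\end{theo}

Part \ref{LLL:sym} for infinite $\mathcal{B}$ follows from the finite case by compactness. We also use the following consequence of the LLL.

\begin{theo}[Bernshteyn {\cite[Theorem~1.2]{Ber20}}]\label{theo:trap}
If $C \subseteq 2^\Gm$ is nonempty and open, then $FC$ contains an entire orbit for every finite set $F \subset \Gm$ of sufficiently large cardinality.
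\end{theo}

\section{Derivation of Theorem~\ref{theo:iso} from Theorem~\ref{theo:super}}\label{sec:spec}

Let $X$ be a faithful flow with specification and with expansivity constant $c$. We show that $X$ has the superposition property.

Fix distinct points $o_0$, $o_1 \in X$ and $\epsilon > 0$ with $10\epsilon < \min\set{c, \varrho(o_0,o_1)}$. In this section, ``shadows'' means ``$\epsilon$-shadows.'' Let $R$ be given by specification for $\epsilon$. Compactness has two consequences. First, specification also applies to infinitely many sets $E_i$. Second, for each open $U \ni x$ there is a finite set $K \subset \Gm$ such that every point shadowing $x$ on $K$ lies in $U$.

Put $\theta \defeq 2^{-|B_{2R}|}$ and choose $m \geq 2$ so large that
\begin{equation}\label{eq:m}
e\,(1-\theta)^m\,(m+1)\,|B_{2R}|^2\,m^4 \,<\, 1.
\end{equation}
Let $Q \subset \Gm$ consist of $m^2$ elements at pairwise distances greater than $4R$, and divide $Q$ into $m$ \emphd{blocks} of size $m$. Fix any $v \in X$ and set
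\[
V \defeq \set{x \in X : \varrho(gx,gv) < \epsilon \text{ for all } g \in B_{2R}Q}.
\]
For a finite set $K \subset \Gm$ and a point $a \in X$, we say that $\gamma \in \Gm$ is
\begin{itemize}
\item \emphd{$K$-exposed} if at least $m$ elements of $Q\gamma$ lie outside $B_RK$;
\item \emphd{$(a,K)$-excluded} if $\varrho(ga, g\gamma^{-1}v) > 2\epsilon$ for some $g \in K \cap B_{2R}Q\gamma$.
\end{itemize}
If $\gamma$ is $(a,K)$-excluded, then $\gamma x \notin V$ for every $x$ that shadows $a$ on $K$.

Let $A$ be the set of all $a \in X$ for which there is a finite set $P(a)$ with the following property: every finite subset of $\Gm$ is contained in a finite set $K$ such that
\begin{equation}\label{eq:sealed}
\text{each } \gamma \notin P(a) \text{ is $K$-exposed or $(a,K)$-excluded.}
\end{equation}
The set $A$ is invariant, since $P(a)\delta^{-1}$ and $K\delta^{-1}$ work for $\delta a$. Also $\Vis(a,V) \subseteq P(a)$, as one sees by taking $K \supseteq Q\gamma$ for a given $\gamma \notin P(a)$.

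\begin{lemma}\label{lemma:fill}
Let $z_1$, \ldots, $z_k \in X$, where $k \geq 0$, and let $E_1$, \ldots, $E_k$ be finite sets at pairwise distances greater than $R$, with union $E$. Then there is $b \in A$ that shadows each $z_i$ on $E_i$ and satisfies $\gamma b \notin V$ for every $E$-exposed $\gamma$.
\end{lemma}

\begin{scproof}
Let $N$ be a maximal subset of $\Gm \setminus B_RE$ with pairwise distances greater than $R$, so that $\Gm = B_R(E \cup N)$. Give the elements $h \in N$ independent uniform bits $\omega(h)$. Say that $h \in N \cap B_{2R}Q\gamma$ \emphd{kills} $\gamma$ if
\[
\varrho(o_{\omega(h)}, h\gamma^{-1}v) > 5\epsilon.
\]
At least one of the two values of $\omega(h)$ has this effect.

For $\gamma \in \Gm$ and an $m$-element set $S \subseteq Q$, consider the bad event that for every $q \in S$, some element of $N \cap B_{2R}q\gamma$ fails to kill $\gamma$. The balls $B_{2R}q\gamma$ are disjoint, so this event has probability at most $(1-\theta)^m$. For each $\gamma$ we use the $m$ events in which $S$ is a block. If $\gamma$ is $E$-exposed, we use one more, with $S\gamma$ disjoint from $B_RE$. Events for $\gamma$ and $\gamma'$ can be neighbors only if $B_{2R}Q\gamma$ meets $B_{2R}Q\gamma'$, so each event has fewer than $(m+1)|B_{2R}|^2m^4$ neighbors. By \eqref{eq:m} and Theorem~\ref{theo:LLL}\ref{LLL:sym}, there is a solution $\omega$.

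Specification gives a point $b$ that shadows each $z_i$ on $E_i$ and satisfies $\varrho(hb, o_{\omega(h)}) \leq \epsilon$ for all $h \in N$. If $h$ kills $\gamma$, then $\varrho(hb,h\gamma^{-1}v) > 4\epsilon$, so $\gamma$ is $(b,\set{h})$-excluded. When $\gamma$ is $E$-exposed, there is $q \in Q$ with $q\gamma \notin B_RE$ such that all elements of $N \cap B_{2R}q\gamma$ kill $\gamma$. This set is nonempty, and hence $\gamma b \notin V$.

To see that $b \in A$, put $P(b) \defeq \set{\gamma : Q\gamma \cap B_{2R}E \neq \0}$ and consider $K = B_R(E \cup N_0)$ for finite $N_0 \subseteq N$. These sets exhaust $\Gm$. Suppose that $\gamma \notin P(b)$ is not $K$-exposed. Then some block $S$ satisfies $S\gamma \subseteq B_RK$, and therefore $S\gamma \subseteq B_{2R}N_0$. For some $q \in S$, all elements of $N \cap B_{2R}q\gamma$ kill $\gamma$. One of them lies in $N_0 \subseteq K$, so $\gamma$ is $(b,K)$-excluded.
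\end{scproof}

The case $k = 1$ shows that $A$ is dense. To verify \ref{S2}, take $a \in A$ and open $U \ni a$. Choose $K$ satisfying \eqref{eq:sealed} so that every point shadowing $a$ on $K$ lies in $U$, choose $\rho$ with $K \subseteq B_\rho$, and let
\[
r(a,U) \defeq \rho + R + \diam Q.
\]
Given triples $(a_i,U_i,\gamma_i)$ as in \ref{S2}, with associated sets $K_i$, apply Lemma~\ref{lemma:fill} to $E_i \defeq K_i\gamma_i$ and $z_i \defeq \gamma_i^{-1}a_i$. For the resulting $b \in A$, the point $\gamma_ib$ shadows $a_i$ on $K_i$, so it lies in $U_i$. Let $\gamma \notin \bigcup_i P(a_i)\gamma_i$. If $\gamma$ is $E$-exposed, then $\gamma b \notin V$. Otherwise, since $Q\gamma$ meets at most one of the sets $B_RE_i$, there is $i$ such that $\gamma\gamma_i^{-1}$ is not $K_i$-exposed. By \eqref{eq:sealed} it is $(a_i,K_i)$-excluded, and again $\gamma b \notin V$. This proves \ref{S2}.

\begin{lemma}\label{lemma:far}
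For each $\gamma \neq \one$, there are infinitely many $\delta \in \Gm$ such that $\varrho(\delta z, \delta\gamma z) > 2\epsilon$ for some $z \in X$.
\end{lemma}

\begin{scproof}
The condition says that $\delta\gamma\delta^{-1}$ moves some point by more than $2\epsilon$. By specification applied to $o_0$ and $o_1$, it holds whenever $|\delta\gamma\delta^{-1}| > R$. This settles the case when $\gamma$ has infinitely many conjugates. Otherwise the centralizer of $\gamma$ is infinite. By faithfulness and expansivity, the condition holds for some $\delta$, and hence on a whole coset of the centralizer.
\end{scproof}

It remains to verify \ref{S1}. Choose a finite set $E_0$ such that every point shadowing $v$ on $E_0$ lies in $V$, and let $P_0 \defeq \set{\gamma : Q\gamma \cap B_RE_0 \neq \0}$. For each $\gamma \in P_0 \setminus \set{\one}$, pick $\delta_\gamma$ and $z_\gamma$ as in Lemma~\ref{lemma:far}, in such a way that $E_0$ and the sets $E_\gamma \defeq \set{\delta_\gamma, \delta_\gamma\gamma}$ are at pairwise distances greater than $2R + \diam Q$. Apply Lemma~\ref{lemma:fill} to these sets and the points $v$, $z_\gamma$. We get $b \in A \cap V$ with $\gamma b \neq b$ for all $\gamma \in P_0 \setminus \set{\one}$. If $\gamma \notin P_0$, then at most two elements of $Q\gamma$ lie in $B_RE$. As $m^2 - 2 \geq m$, such $\gamma$ is $E$-exposed, so $\gamma b \notin V$ and in particular $\gamma b \neq b$. Thus $X$ has the superposition property, and Theorem~\ref{theo:iso} follows from Theorem~\ref{theo:super}.

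\section{Proof of Theorem~\ref{theo:super}}\label{sec:super}

Recall that a \emphd{$\pi$-base} is a family of nonempty open sets such that every nonempty open set contains one of them.

\begin{lemma}\label{lemma:pibase}
Let $A$, $A'$ be dense invariant subspaces of $\Gm$-spaces $X$, $X'$. Suppose that $(\gamma M_n)_{\gamma \in \Gm, n \in \N}$ and $(\gamma M'_n)_{\gamma \in \Gm, n \in \N}$ are $\pi$-bases of $A$ and $A'$, and that $\gamma M_i$ meets $\delta M_j$ if and only if $\gamma M'_i$ meets $\delta M'_j$. Then $X$ and $X'$ are generically isomorphic.
\end{lemma}

\begin{scproof}
For $J \subseteq \Gm \times \N$, let $J^\perp$ consist of the pairs $(\gamma,i)$ such that $\gamma M_i \cap \delta M_j = \0$ for all $(\delta,j) \in J$. The map $O \mapsto \set{(\gamma,i) : \gamma M_i \subseteq O}$ is an order isomorphism from the regular open subsets of $A$ onto the sets of the form $J^\perp$. These sets are the same for $A$ and $A'$. Since $A$ and $A'$ are dense, the regular open algebras of $X$ and $X'$, that is, their algebras of Borel sets modulo meager sets, are equivariantly isomorphic.

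By Sikorski's theorem \cite[Theorem~15.10]{Kec}, the isomorphism is induced by a Borel bijection between comeager sets, unique up to a meager set. This bijection preserves meager sets in both directions, and by uniqueness it is equivariant on a comeager set. Borel maps are continuous on comeager sets \cite[Theorem~8.38]{Kec}, so it restricts to an equivariant homeomorphism between invariant dense $G_\delta$ sets.
\end{scproof}

Let $X$ and $X'$ have the superposition property. We use the notation of Definition~\ref{defn:super}, with primes for $X'$. We may assume that $A$ is countable: start with a countable dense subset containing the point from \ref{S1}, and close it under the action and under superpositions in which the sets $U_i$ come from a countable base. From now on we work in $A$ with the relative topology. Being countable and metrizable, $A$ has a base of clopen sets. The same applies to $A'$.

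A neighborhood $U$ of $a \in A$ \emphd{respects} a clopen set $M \subseteq V$ if, for all $x \in U$ and $g \in P(a)$, we have $gx \in M$ exactly when $ga \in M$. All sufficiently small neighborhoods of $a$ respect $M$. If $b$ is a superposition of triples $(a_i,U_i,\gamma_i)$ and each $U_i$ respects $M$, then
\begin{equation}\label{eq:respect}
\Vis(b,M) = \bigcup\nolimits_i \Vis(a_i,M)\gamma_i.
\end{equation}

For each $n \in \N$ we shall construct a point $a_n \in A$, clopen sets $M_n \subseteq U_n$ containing $a_n$, and corresponding objects in $A'$. We shall also choose a finite set $p_n \subset n \times \Gm$, an element $t_n \in \Gm$, and numbers $\rho_n$, $R_n$; these are common to the two spaces. For $c \subseteq \N \times \Gm$, write $c\gamma \defeq \set{(i,g\gamma) : (i,g) \in c}$, and let
\[
\mu_n(x) \defeq \set{(i,g) \in n \times \Gm : gx \in M_i}.
\]
The requirements, in both spaces, are as follows (with $R_{-1} \defeq 0$):
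\begin{enumerate}[label=(I\arabic*)]
\item\label{I1} $\mu_n(a_n) = p_n$;
\item\label{I2} the neighborhood $U_n$ of $a_n$ respects $M_i$ for all $i < n$, and $gU_n \cap U_n = \0$ for $g \in P(a_n) \setminus \set{\one}$;
\item\label{I3} $U_0 \subseteq V$, and $U_n \subseteq U_{n-1} \cap t_{n-1}^{-1}U_{n-1}$ for $n \geq 1$;
\item\label{I4} $P(a_n) \subseteq B_{\rho_n}$, $\ \rho_n \geq R_{n-1}$, $\ |t_n| > 2r(a_n,U_n)$, and $R_n = |t_n| + 2\rho_n$.
\end{enumerate}
The set $M_n$ is then defined by
\[
M_n \defeq \set{x \in A : \Vis(x,U_n) \cap B_{R_n} = \set{\one} \text{ and } \mu_n(x) \cap (n \times B_{R_n}) = p_n}.
\]
It is clopen. It contains $a_n$, because $\Vis(a_n,U_n) = \set{\one}$ by \ref{I2} and $p_n \subseteq n \times B_{\rho_n}$.

Put $c_n \defeq p_n \cup \set{(n,\one)}$. An \emphd{$n$-layout} is a finite set $L \subset n \times \Gm$ such that for all distinct $(j,g)$, $(k,f) \in L$ with $k \leq j$, the set $c_kf$ is disjoint from $\N \times B_{R_j}g$. In particular, $d(g,f) > R_j$. Let $c(L) \defeq \bigcup_{(j,g) \in L} c_jg$. The next lemma describes the possible arrangements of markers in terms of the common data alone.

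\begin{lemma}\label{lemma:layout}
Suppose that the construction has been carried out for all indices less than $n$. Then
\[
\set{\mu_n(x) : x \in A} = \set{c(L) : L \text{ is an $n$-layout}}.
\]
\end{lemma}

\begin{scproof}
Let $x \in A$ and $\mu \defeq \mu_n(x)$, a finite set. By the definition of $M_j$, if $(j,g) \in \mu$, then
\begin{equation}\label{eq:window}
\set{(i,h) \in \mu : i \leq j,\ d(h,g) \leq R_j} = c_jg.
\end{equation}
Say that $(j,g) \in \mu$ \emph{covers} the elements of $p_jg$. This relation is transitive, by \eqref{eq:window} and the inequality $\rho_j + \rho_k \leq R_k$ for $j \leq k$. Hence $\mu = c(L)$, where $L$ is the set of uncovered elements of $\mu$. Let $(j,g)$, $(k,f) \in L$ be distinct, with $k \leq j$. If $c_kf$ meets $\N \times B_{R_j}g$, then it meets $c_jg$ by \eqref{eq:window}, so $d(f,g) \leq 2\rho_j \leq R_j$. By \eqref{eq:window} again, $(j,g)$ covers $(k,f)$, which is impossible. So $L$ is an $n$-layout.

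Conversely, let $L$ be an $n$-layout. By \ref{I4}, the triples $(a_j,U_j,g)$ for $(j,g) \in L$ have a superposition $b$. We first claim that
\begin{equation}\label{eq:nospurious}
\text{if } (j,g) \in L,\ h \in P(a_j)g,\ j \leq i < n, \text{ and } hb \in U_i, \quad\text{then } h = g \text{ and } i = j.
\end{equation}
Both $gb$ and $hb$ lie in $U_j$, so $h = g$ by \ref{I2}. If $i > j$, then $t_jgb \in U_j \subseteq V$ by \ref{I3}, so $t_jg \in P(a_k)f$ for some $(k,f) \in L$. Since $t_j \neq \one$, what we just proved shows that $(k,f) \neq (j,g)$. But $d(g,f) \leq |t_j| + \rho_k \leq R_{\max\set{j,k}}$ by \ref{I4}, contrary to the definition of a layout. This proves \eqref{eq:nospurious}.

We now show by induction on $i < n$ that $\Vis(b,M_i) = \set{h : (i,h) \in c(L)}$. By \eqref{eq:nospurious}, both sides are contained in the union of the sets $P(a_j)g$ with $(j,g) \in L$ and $j \geq i$. For $j > i$ they agree on $P(a_j)g$, by \ref{I1} and \ref{I2}. For $j = i$, the only possible element of $\Vis(b,M_i)$ in $P(a_j)g$ is $g$. It remains to check that $gb \in M_i$ whenever $(i,g) \in L$.

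Consider any other $(k,f) \in L$. If $k > i$, then $P(a_k)f$ misses $B_{R_i}g$, as $R_k - \rho_k \geq R_i$. If $k \leq i$, then $c_kf$ misses $\N \times B_{R_i}g$, and by \eqref{eq:nospurious} the only possible element of $\Vis(b,U_i)$ in $P(a_k)f$ is $f$. Together with the inductive hypothesis, this gives
\[
\Vis(b,U_i) \cap B_{R_i}g = \set{g} \qquad\text{and}\qquad \mu_i(b) \cap (i \times B_{R_i}g) = p_ig.
\]
Thus $gb \in M_i$, and so $\mu_n(b) = c(L)$.
\end{scproof}

We turn to the construction. Let $W_1$, $W_2$, \ldots{} list the nonempty members of countable bases of $A$ and $A'$. For $n = 0$, take $a_0$, $a_0'$ from \ref{S1} and $p_0 \defeq \0$. Choose $U_0$, $U_0'$ small enough for \ref{I2} and \ref{I3}, and then $\rho_0$, $t_0$, $R_0$ satisfying \ref{I4} in both spaces.

Let $n \geq 1$. By symmetry, we may assume that $W_n \subseteq A$. We collect three points of $A$ and three points of $A'$ with matching values of $\mu_n$ and $\mu'_n$.
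\begin{itemize}
\item Pick $w \in W_n$. By Lemma~\ref{lemma:layout}, there is $w' \in A'$ with $\mu_n'(w') = \mu_n(w)$.
\item Let $u$ be a superposition of $(a_{n-1},U_{n-1},\one)$ and $(a_{n-1},U_{n-1},t_{n-1})$, and define $u'$ likewise. By \ref{I2}, $\Vis(u,U_{n-1}) = \set{\one,t_{n-1}}$. Since $|t_{n-1}| \leq R_{n-1}$, the point $u$ never visits $M_{n-1}$. So \eqref{eq:respect} gives $\mu_n(u) = p_{n-1} \cup p_{n-1}t_{n-1} = \mu'_n(u')$.
\item The point $a_0$ visits $U_0$ only once, so by \ref{I3} it visits no $U_i$ with $0 < i < n$. Therefore $\mu_n(a_0) = \set{(0,\one)} = \mu'_n(a'_0)$.
\end{itemize}
Choose neighborhoods of $u$, $w$, $a_0$ that respect $M_0$, \ldots, $M_{n-1}$, the first inside $U_{n-1} \cap t_{n-1}^{-1}U_{n-1}$ and the second inside $W_n$. Do the same in $A'$, omitting the condition involving $W_n$. Using these neighborhoods, let $a_n$ be a superposition of the five points $u$, $w$, $a_0$, $a_0$, $a_0$ at positions $\one$, $\gamma_1$, $\gamma_2$, $\gamma_3$, $\gamma_4$, and define $a'_n$ with the same positions. The positions are chosen one at a time, far enough apart for \ref{S2} to apply in both spaces. We also require that $\gamma_4 \notin SS^{-1}S$, where
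\[
S \defeq \Vis(u,M_0) \cup \Vis(w,M_0)\gamma_1 \cup \set{\gamma_2,\gamma_3}.
\]
By \eqref{eq:respect}, $\mu_n(a_n) = \mu_n'(a_n')$, and we let $p_n$ be this set.

The points $a_n$ and $a_n'$ have trivial stabilizers. Indeed, if $\gamma \neq \one$ fixes one of them, then right multiplication by $\gamma$ permutes the set $\Vis(a_n,M_0) = \Vis(a'_n,M'_0) = S \cup \set{\gamma_4}$. Then $\gamma_4\gamma \in S$, and since $|S| \geq 2$, some $s \in S$ has $s\gamma \in S$. This gives $\gamma_4 = (\gamma_4\gamma)(s\gamma)^{-1}s \in SS^{-1}S$, a contradiction.

Hence all sufficiently small clopen neighborhoods $U_n \ni a_n$ and $U'_n \ni a'_n$ satisfy \ref{I2} and \ref{I3}, as well as $\gamma_1U_n \subseteq W_n$. Fix such neighborhoods, and then choose $\rho_n$, $t_n$, $R_n$ satisfying \ref{I4} in both spaces. This completes the construction.

Each $W_n$ contains a translate of $M_n$ or of $M_n'$, so these translates form $\pi$-bases of $A$ and $A'$. By Lemma~\ref{lemma:layout}, $g^{-1}M_i$ meets $h^{-1}M_j$ if and only if $(i,g)$, $(j,h) \in c(L)$ for some $(\max\set{i,j}+1)$-layout $L$, and the same holds in $A'$. Lemma~\ref{lemma:pibase} now finishes the proof.

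\section{Proof of Theorem~\ref{theo:disj}}\label{sec:disj}

The implication \ref{it:join}$\Rightarrow$\ref{it:trans} is contained in the next lemma, whose proof extends the argument of \cite[\S2]{Ber20}.

\begin{lemma}\label{lemma:transient}
Suppose that $Z \neq X \times 2^\Gm$ is a joining whose projection to $2^\Gm$ is a generic factor map. Then $X$ is transient.
\end{lemma}

\begin{scproof}
Pick a nonempty open $U \subseteq X$ and a nonempty clopen $C \subseteq 2^\Gm$ such that $U \times C$ misses $Z$. If no point visits $U$ infinitely often, we are done. Otherwise, there are arbitrarily large finite sets $F$ for which $V \defeq \bigcap_{\sigma \in F}\sigma U$ is nonempty. By Theorem~\ref{theo:trap}, we may choose $F$ so that $FC$ contains the orbit of some point $y$. Since $Z$ is invariant, it misses $V \times FC$.

Let $W \subseteq X$ be nonempty and open. The set $Z \cap (W \times 2^\Gm)$ contains a compact set with nonempty interior in $Z$, whose projection to $2^\Gm$ has nonempty interior. So there is $(x,y') \in Z$ such that $x \in W$ and $y'$ differs from $y$ in finitely many coordinates. As $FC$ is clopen, $\gamma y' \in FC$ for all but finitely many $\gamma$. Hence $\Vis(x,V)$ is finite.
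\end{scproof}

Here is how Theorem~\ref{theo:GTWZ} follows. Given a joining of a minimal flow $X$ with $2^\Gm$, pass to a subjoining $Z$ that is minimal under inclusion. If $O \subseteq Z$ is nonempty and open, then $Z \setminus \Gm O$ projects to a proper closed invariant, hence nowhere dense, subset of $2^\Gm$. So the projection of $O$ is nonmeager. Since $X$ is not transient, Lemma~\ref{lemma:transient} gives $Z = X \times 2^\Gm$.

\begin{scproof}[Proof of \ref{it:trans}$\Rightarrow$\ref{it:join}]
Choose a nonempty open set $V$ such that $A \defeq \set{a : \Vis(a,\overline{V}) \text{ is finite}}$ is dense. Let $Z$ be the closure of the invariant set
\[
Z_0 \defeq \set{(a,y) \in A \times 2^\Gm : y(g) = 1 \text{ for all } g \in \Vis(a,\overline{V})}.
\]
It misses $V \times \set{y : y(\one) = 0}$. Take $(a,y) \in Z_0$ and a basic neighborhood $O \defeq U \times \set{y' : y'|_L = y|_L}$ of it, with $L$ finite. The projection of $O \cap Z_0$ to $2^\Gm$ contains every point that agrees with $y$ on the finite set $L \cup \Vis(a,\overline V)$. Its projection to $X$ contains every $a' \in A \cap U$ with $ga' \notin \overline{V}$ for all $g \in L \setminus \Vis(a,\overline V)$. So both projections are somewhere dense. Finally, $Z$ projects onto $X$ because $A$ is dense, and onto $2^\Gm$ because $2^\Gm$ is transitive. Thus $Z$ is a proper generic joining.
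\end{scproof}

For \ref{it:sinai}$\Rightarrow$\ref{it:join}, note that the closure of the graph of a generic factor map $\pi$ from $X$ to $2^\Gm$ is a generic joining. It is proper because $\pi$ is continuous on its domain.

\begin{scproof}[Proof of \ref{it:trans}$\Rightarrow$\ref{it:sinai}]
Let $V$ be a nonempty open set such that $A \defeq \set{a : \Vis(a,V) \text{ is finite}}$ is dense. Call a set \emph{small} if it is covered by finitely many translates of $V$. A point of $A$ visits each small set finitely often. Starting with $C_0 = C_1 = \0$, we enlarge a pair of disjoint small closed sets $C_0$, $C_1$ in countably many steps of two kinds.

There is a step of the first kind for each nonempty member $W$ of a countable base. We pick $a_W \in A \cap W$ and record the finite partial function $\phi_W \defeq \set{(g,i) : ga_W \in C_i}$. We then \emph{freeze} the orbit of $a_W$, meaning that later additions to $C_0$ and $C_1$ must avoid it.

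At some later time, there is a step of the second kind for each finite partial function $\psi \supseteq \phi_W$ from $\Gm$ to $2$ whose domain $D$ contains $\one$. The set
\[
O \defeq \set{x \in W : gx \notin C_{1-\psi(g)} \text{ for all } g \in D}
\]
is open and contains $a_W$. By the assumptions on $X$, comeagerly many points lie in $\Gm V$, have trivial stabilizer, and avoid the frozen orbits. Pick such a point $x \in O$. The finitely many orbits frozen so far meet each translate of $V$ in a finite set. Hence $x$ has a small closed neighborhood $M \subseteq O$ that misses these orbits and whose translates $gM$, $g \in D$, are pairwise disjoint. Add $gM$ to $C_{\psi(g)}$ for each $g \in D$.

Let $G_i$ be the union of the interiors of all the sets ever added to $C_i$. Then $G_0$ and $G_1$ are disjoint open sets with dense union. On $X_0 \defeq \bigcap_\gamma \gamma(G_0 \cup G_1)$, define $\pi(x)(g) \defeq i$ if $gx \in G_i$. This map is continuous and equivariant. By the steps of the second kind, $\pi(W \cap X_0)$ is dense in the cylinder $\set{y : y \supset \phi_W}$. Since $2^\Gm$ is transitive, $\pi(X_0)$ is dense, and $\pi$ is a generic factor map.
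\end{scproof}

\section{Proof of Theorem~\ref{theo:factor}}\label{sec:factor}

Suppose first that $\pi$ is a generic factor map from $2^\Gm$ to $X$. For nonempty open $U \subseteq X$, choose a cylinder whose intersection with the domain of $\pi$ is mapped into $U$, and let $r(U)$ be such that this cylinder depends only on the coordinates in $B_{r(U)}$. Finitely many cylinders depending on disjoint sets of coordinates have a common point in the domain of $\pi$. This gives the join property.

Conversely, let $X$ have the join property, and fix a complete metric on $X$. By Theorem~\ref{theo:KW}, it suffices to find a generic factor map from $\N^\Gm$ to $X$. Call $y \in \N^\Gm$ \emph{finite} if $\supp y \defeq \set{g : y(g) \neq 0}$ is finite. Let $(y_n,W_n)$, $n \geq 1$, list all pairs consisting of a finite point and a nonempty member of a countable base of $X$, each pair infinitely often.

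For $n \geq 1$ we define $z_n \in \Gm$, a radius $R_n$, a cylinder $C_n \subseteq \set{y : y(z_n) = n}$, and a nonempty open set $U_n \subseteq X$. An \emphd{occurrence} in $y \in \N^\Gm$ is a pair $(j,\gamma)$ with $\gamma y \in C_j$; this implies $y(z_j\gamma) = j$. For finite $y$, let $O(y)$ be the intersection of the finitely many sets $\gamma^{-1}U_j$, where $(j,\gamma)$ is an occurrence in $y$. Note that $O(y)$ is already defined at stage $n$ if $\max y < n$.

Put $R_0 \defeq 0$. At stage $n$, unless $\max y_n < n$ and $W_n \subseteq O(y_n)$, replace $(y_n,W_n)$ by $(0,X)$. Choose $U_n$ of diameter at most $1/n$ with $\overline{U_n} \subseteq W_n$. Let $S_n \defeq B_n \cup B_{R_{n-1}}\supp y_n$, pick $z_n \notin S_n$, and let $\hat y_n$ be obtained from $y_n$ by putting the value $n$ at $z_n$. Choose $R_n \geq \max\set{R_{n-1}, 2r(z_nU_n)}$ with $S_n \subseteq B_{R_n}z_n$, and set
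\[
C_n \defeq \set{y \in \N^\Gm : y \text{ agrees with } \hat y_n \text{ on } B_{R_n}z_n}.
\]

\begin{lemma}\label{lemma:occ}
If $(n,\gamma)$ and $(j,\delta)$ are distinct occurrences in a point $y$ and $j \leq n$, then either $d(z_n\gamma,z_j\delta) > R_n$, or else $j < n$ and $\gamma^{-1}U_n \subseteq \delta^{-1}U_j$.
\end{lemma}

\begin{scproof}
We may assume that $\gamma = \one$. If $z_j\delta \in B_{R_n}z_n$, then $\hat y_n(z_j\delta) = j$. The occurrences are distinct, so $j < n$ and $z_j\delta \in \supp y_n$. Then $B_{R_j}z_j\delta \subseteq S_n$, and $y$ agrees with $y_n$ on $S_n$. So $(j,\delta)$ is an occurrence in $y_n$, and $U_n \subseteq O(y_n) \subseteq \delta^{-1}U_j$.
\end{scproof}

Consider finitely many occurrences in a single point. After discarding those made redundant by the second alternative of Lemma~\ref{lemma:occ}, we can apply the join property to the sets $z_jU_j$ at the positions $z_j\gamma$. Hence the corresponding sets $\gamma^{-1}U_j$ have a common point. In particular, $O(y) \neq \0$ for all finite $y$. The lemma also shows that $O(\hat y_n) = U_n$. By construction,
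\begin{equation}\label{eq:dense}
\parbox{0.85\textwidth}{if $y$ is finite and $W \subseteq O(y)$ is nonempty and open, then each neighborhood of $y$ contains $C_n$ for infinitely many $n$ with $\overline{U_n} \subseteq W$.}
\end{equation}

Let $Y$ be the set of points all of whose translates lie in infinitely many $C_n$. By \eqref{eq:dense}, it is an invariant dense $G_\delta$ set. For $y \in Y$, the sets $\overline{U_n}$ with $y \in C_n$ have the finite intersection property and diameters tending to $0$. Let $\pi(y)$ be their unique common point. The map $\pi$ is continuous, since $\pi(C_n \cap Y) \subseteq \overline{U_n}$. If $\gamma y \in C_j$, then $\gamma^{-1}U_j$ meets every $U_n$ with $y \in C_n$, so $\gamma\pi(y) \in \overline{U_j}$. Thus $\pi$ is equivariant.

Applying \eqref{eq:dense} to $y = 0$ shows that $\pi(Y)$ is dense. Applying it to $\hat y_n$ shows that $\pi(C_n \cap Y)$ is dense in $U_n$. As the sets $C_n$ form a $\pi$-base, $\pi$ is a generic factor map.

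\section{Proof of Theorem~\ref{theo:example}}\label{sec:example}

We distinguish our example from $2^\Gm$ by the following invariant.

\begin{lemma}\label{lemma:invariant}
If $X$ is generically isomorphic to $2^\Gm$, then there are disjoint nonempty open sets $V_0$, $V_1 \subseteq X$ with the following property. For each nonempty open $W \subseteq X$ there are a finite set $P \subset \Gm$ and a number $r$ such that, whenever $\Lambda \subset \Gm$ is finite with pairwise distances greater than $r$ and $L \subset \Gm$ is finite, some $x \in X$ satisfies
\[
\Lambda \subseteq \Vis(x,W), \qquad L \cap P\Lambda \subseteq \Vis(x,V_1), \qquad L \setminus P\Lambda \subseteq \Vis(x,V_0).
\]
\end{lemma}

\begin{scproof}
In $2^\Gm$, let $V_i \defeq \set{x : x(\one) = i}$, choose a cylinder inside $W$, and let $P$ be the set of coordinates at which it prescribes the value $1$. The property only asserts that certain open sets are empty or nonempty, so it passes to and from invariant dense subspaces.
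\end{scproof}

The flow $X$ will consist of subsets of $\N \times \Gm$, with the product topology and the action $\gamma \cdot x \defeq x\gamma^{-1}$ (in the notation of \S\ref{sec:super}). The \emph{support} of such a subset is its projection to $\Gm$. We forbid the patterns that Lemma~\ref{lemma:invariant} would produce, and we leave enough free choices for the LLL to recover the join property. The use of the LLL against a sequence of ever larger forbidden patterns follows Aubrun, Barbieri, and Thomass\'e \cite{ABT}.

For $n \geq 1$, let $q_n$ list the finite subsets of $\N \times \Gm$, and let $(k_n,\ell_n,P_n)$ list the triples consisting of two natural numbers and a finite subset of $\Gm$, with every item appearing infinitely often. Put $m_n \defeq \max\set{k_n,\ell_n} + 1$.

At stage $n$ we define finitely many finite subsets of $\N \times \Gm$, the \emphd{tiles} of level $n$, and radii $\rho_n$, $R_n$. A \emphd{mosaic} is a finite union $\bigcup_i \tau_ig_i$, where $\tau_i$ is a tile of level $n_i$ and $d(g_i,g_j) > R_{\max\set{n_i,n_j}}$ for $i \neq j$. The only tile of level $0$ is $\tau_{0,0} \defeq \set{(0,\one)}$; set $p_0 \defeq \0$ and $\rho_0 = R_0 \defeq 0$. Stage $n \geq 1$ has two parts.

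\emph{The test.} Choose a finite set $\Lambda_n$ with at least two elements and pairwise distances greater than $n + 2\rho_{n-1}$, so large that
\begin{equation}\label{eq:load}
|B_{\rho_{n-1}}| \cdot |\Lambda_n| \cdot \left(1 - \tfrac{1}{2n}\right)^{|\Lambda_n|} \leq 2^{-n-1}.
\end{equation}
Let $L_n \defeq B_{2\rho_{n-1}}\Lambda_n$ and $D_n \defeq \max_{1 \leq j \leq n}\diam L_j$. If $m_n < n$, we say that $x \subseteq \N \times \Gm$ \emphd{fails test $n$ at $\gamma$} when $(m_n,\lambda\gamma) \in x$ for all $\lambda \in \Lambda_n$ and, for all $g \in L_n$,
\[
(k_n,g\gamma) \in x \implies g \in P_n\Lambda_n, \qquad\qquad (\ell_n,g\gamma) \in x \implies g \notin P_n\Lambda_n.
\]
If $m_n \geq n$, nothing fails test $n$. A set \emphd{passes} a test if it fails it at no $\gamma$.

\emph{The tiles.} Let $p_n \defeq q_n$ if $q_n$ is a mosaic of tiles of levels less than $n$ that passes tests $1$, \ldots, $n$, and $p_n \defeq \0$ otherwise. Pick $\sigma_n$ such that $B_{\rho_{n-1}}\sigma_n$ is at distance greater than $R_{n-1} + D_n$ from $B_n$ and from the support of $p_n$. The tiles of level $n$ are
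\[
\tau_{n,k} \defeq \set{(n,\one)} \cup p_n \cup \tau_{k,0}\sigma_n, \qquad k < n.
\]
Note that $\tau_{n,k} \setminus \set{(n,\one)}$ is a mosaic. Choose $\rho_n \geq \rho_{n-1}$ so that these tiles are supported in $B_{\rho_n}$, and put $R_n \defeq 2\rho_n + n + D_n$.

Call a mosaic \emphd{good} if it passes all the tests, and let $X$ be the closure of the set of good mosaics. This is a $\Gm$-flow. Failing a given test at a given $\gamma$ is a clopen condition, so every point of $X$ passes all the tests. Let $M_n \defeq \set{x \in X : (n,\one) \in x}$.

\begin{lemma}\label{lemma:tiles}
Every tile is good. Every nonempty open subset of $X$ contains $M_n$ for infinitely many $n$, and $\gamma M_n \cap M_n = \0$ for $\gamma \in B_n \setminus \set{\one}$.
\end{lemma}

\begin{scproof}
We show by induction on $n$ that $\tau_{n,k}$ passes test $j$. If $j > n$, the support of the tile contains at most one element of any set $\Lambda_j\gamma$. If $j \leq n$, the test ignores $(n,\one)$, and $L_j\gamma$ meets the support of at most one of $p_n$ and $\tau_{k,0}\sigma_n$. Both of these pass test $j$. In particular, $M_n \neq \0$ for all $n$.

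Next, a mosaic $x$ containing $(n,\one)$ agrees with $\set{(n,\one)} \cup p_n$ on $(n+1) \times B_n$. We prove this by induction on the highest level in $x$. Let $\tau g$ be the translated tile of $x$ containing $(n,\one)$, and let $n' \geq n$ be its level. By the choice of the radii, the other tiles of $x$ are supported outside $B_n$. If $n' = n$, then $g = \one$ and the claim follows from the choice of $\sigma_n$. If $n' > n$, apply the inductive hypothesis to $\tau g \setminus \set{(n',g)}$.

The same statement then holds for all $x \in M_n$, which gives $\gamma M_n \cap M_n = \0$ for $\gamma \in B_n \setminus \set{\one}$. Finally, each good mosaic $p$ equals $p_n$ for infinitely many $n$, and for large such $n$ the set $M_n$ lies in any given neighborhood of $p$.
\end{scproof}

\begin{lemma}\label{lemma:joinX}
The flow $X$ has the join property.
\end{lemma}

\begin{scproof}
By Lemma~\ref{lemma:tiles}, it suffices to find a good mosaic containing given pairs $(n_i,g_i)$, finitely many in number, with $d(g_i,g_{i'}) > R_{n_i} + R_{n_{i'}}$ for $i \neq i'$. Choose $\kappa_i \in \set{0,\ldots,n_i-1}$ independently and uniformly at random, with $\kappa_i \defeq 0$ if $n_i = 0$, and consider the mosaic $x \defeq \bigcup_i \tau_{n_i,\kappa_i}g_i$. Its tiles are supported in the disjoint balls $T_i \defeq B_{\rho_{n_i}}g_i$.

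Call a pair $(j,\gamma)$ \emph{dangerous} if for each $\lambda \in \Lambda_j$ there is an index $i = i(\lambda)$ with $\lambda\gamma \in T_i$ and $m_j \leq n_i < j$. If $x$ fails test $j$ at $\gamma$, then $(j,\gamma)$ is dangerous. Indeed, $(m_j,\lambda\gamma)$ belongs to a tile of level $n_i \geq m_j$. If we had $n_i \geq j$, then $L_j\gamma$ would meet no other ball $T_{i'}$, and this tile alone would fail the test.

Let $(j,\gamma)$ be dangerous. The indices $i(\lambda)$ are distinct, by the spacing of $\Lambda_j$; in particular, there are finitely many dangerous pairs. For $i = i(\lambda)$, the element $g \defeq \sigma_{n_i}g_i\gamma^{-1}$ lies in $L_j$, and $(\kappa_i,g\gamma) \in x$. So one particular value of $\kappa_i$ prevents $x$ from failing test $j$ at $\gamma$, namely $\ell_j$ if $g \in P_j\Lambda_j$ and $k_j$ otherwise. This value is available, as $k_j$, $\ell_j < n_i$. Let $E_{j,\gamma}$ be the event that none of the variables $\kappa_{i(\lambda)}$ takes its preventing value. Then
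\[
\mathbb{P}[E_{j,\gamma}] = \prod_{\lambda \in \Lambda_j}\Bigl(1 - \frac{1}{n_{i(\lambda)}}\Bigr).
\]
Give this event the weight $w(E_{j,\gamma}) \defeq (1 - \frac{1}{2j})^{|\Lambda_j|}$. A variable $\kappa_i$ with $n_i \geq 1$ is involved only in events with $j > n_i$, and in at most $|B_{\rho_{j-1}}||\Lambda_j|$ events for each such $j$. By \eqref{eq:load}, their total weight is at most $2^{-n_i-1} \leq 1/(2n_i)$. Therefore, with $E'$ ranging over the neighbors of $E_{j,\gamma}$,
\[
w(E_{j,\gamma})\prod_{E'}(1 - w(E')) \,\geq\, \prod_{\lambda \in \Lambda_j}\Bigl(1 - \frac{1}{2n_{i(\lambda)}}\Bigr)^2 \,\geq\, \mathbb{P}[E_{j,\gamma}].
\]
By Theorem~\ref{theo:LLL}\ref{LLL:gen}, some choice of the $\kappa_i$ makes $x$ good.
\end{scproof}

By Lemma~\ref{lemma:joinX} and Theorem~\ref{theo:factor}, $X$ is transitive and is a generic factor of $2^\Gm$. By Lemma~\ref{lemma:tiles}, it is essentially free. It has no isolated points, since such a point would be a mosaic lying in infinitely many sets $M_n$. It is transient, since mosaics visit $M_0$ finitely often. Hence $2^\Gm$ is a generic factor of $X$, by Theorem~\ref{theo:disj}.

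Suppose that $X$ is generically isomorphic to $2^\Gm$, and take $V_0$, $V_1$ from Lemma~\ref{lemma:invariant}. Choose $k$, $\ell$ with $M_k \subseteq V_1$ and $M_\ell \subseteq V_0$. Let $m \defeq \max\set{k,\ell} + 1$, and let $P$ and $r$ be given by the lemma for $W = M_m$. Pick $n > \max\set{m,r}$ with $(k_n,\ell_n,P_n) = (k,\ell,P)$. The point $x \in X$ that the lemma provides for $\Lambda_n$ and $L_n$ fails test $n$ at $\one$. This contradiction proves Theorem~\ref{theo:example}.

\end{document}
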